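\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{ithm}{Theorem}[section]
\newtheorem{icor}[ithm]{Corollary}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\bb}{\mathfrak{b}}
\newcommand{\tf}{\mathfrak{t}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Wc}{\mathcal{W}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Zc}{\mathcal{Z}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Xt}{\widetilde{X}}
\newcommand{\Vt}{\widetilde{V}}
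\newcommand{\Xtri}{X_{\mathrm{tri}}}
\newcommand{\Utri}{U_{\mathrm{tri}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Ind}{Ind}

\title[Singularities of eigenvarieties]{Bad pairs, Verma modules and the singularities of eigenvarieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that eigenvarieties of higher rank are forced to be singular. Consider a reductive group which is compact at infinity, quasi-split at $p$, and whose absolute root system has a component of rank at least $3$. If the generic multiplicities on one of its eigenvarieties are bounded, we prove that this eigenvariety has infinitely many singular points and a singular locus of codimension at most $3$. The boundedness holds for the usual eigenvarieties of definite unitary groups, which are therefore never smooth in four or more variables. The singularities come from a bad pair of reflections in the sense of Mowlavi, and the argument uses no Galois representations. We then prove that the trianguline variety for $\GL_n$ has points of multiplicity at least $2^{\lfloor n^2/4\rfloor}/n!$, and that its singularities there are not rational when $n\geq40$. Under the Taylor-Wiles hypotheses, every unitary eigenvariety has infinitely many points of this kind.
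\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $p$ be a prime number. An eigenvariety is a rigid analytic space which parametrises the overconvergent $p$-adic eigenforms of finite slope on a reductive group. Understanding its singularities is one of the main reasons for the study of the trianguline variety by Breuil-Hellmann-Schraen \cite{bhs2,bhs3} and by Mowlavi \cite{mow}.

To our knowledge, the singular points found so far are classical points with a special Galois representation. In the examples of Bella\"iche \cite{bel} this representation is reducible. For definite unitary groups, it is proved in \cite{bhs3} that a crystalline point is singular if its refinement is critical enough (see \cite{ber} for results in the other direction), and Hellmann-Hernandez-Schraen \cite{hhs} construct such points in three variables from induced representations. These results leave open the possibility that a typical eigenvariety is smooth.

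We prove that this possibility is excluded from rank $3$ onwards. The reason is combinatorial: it is the existence of the \emph{bad pairs} of Weyl group elements discovered in \cite{mow}. We also show that the singularities become very severe as the rank grows. Here are the precise statements.

\subsubsection*{Singular points on eigenvarieties}

Let $\mathbf G$ be a connected reductive group over $\Q$ such that $\mathbf G(\mathbb R)$ is compact and $\mathbf G_{\Q_p}$ is quasi-split. Fix a tame level and a commutative algebra of Hecke operators away from $p$. Let $Y$ be the associated eigenvariety, or the part of it which belongs to one residual eigensystem, and assume $Y\neq\emptyset$. For $y\in Y$, let $m(y)$ be the dimension of the space of overconvergent eigenforms with eigensystem $y$. We say that $Y$ has \emph{bounded multiplicities} if the generic values of $m$ on the irreducible components of $Y$ are bounded.

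\begin{ithm}[Theorem \ref{thmMain}]\label{ithmMain}
Assume that the absolute root system of $\mathbf G$ has an irreducible component of rank at least $3$ and that $Y$ has bounded multiplicities. Then $Y$ is not smooth. Its singular locus has codimension at most $3$ and contains points of arbitrarily large slope.
\end{ithm}

The multiplicities are bounded as soon as the number of classical automorphic representations with a given weight and a given eigensystem is bounded (Proposition \ref{propBounded}). For the unramified Hecke algebra, Arthur's conjectures predict this for every group. For unitary groups it follows from work of Labesse. By the \emph{unitary setting} we mean the following situation, which is that of \cite{bhs3}:
\begin{itemize}[label=--]
\item $F/F^+$ is a CM extension, unramified at all finite places and split above $p$;
\item $\mathbf G$ is the restriction of scalars of a definite unitary group in $n$ variables for $F/F^+$ which is quasi-split at all finite places;
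\item the tame level $U^p=\prod_uU_u$ is hyperspecial at the inert places;
\item $Y=Y(U^p,\bar\rho)\neq\emptyset$ is the eigenvariety attached to an absolutely irreducible residual representation $\bar\rho$.
\end{itemize}

\begin{icor}[Corollary \ref{corUnitary}]
In the unitary setting with $n\geq4$, the eigenvariety $Y(U^p,\bar\rho)$ has infinitely many singular points, for every $p$, $U^p$ and $\bar\rho$.
\end{icor}

The proof of Theorem \ref{ithmMain} has three ingredients.

The first is an exact functor $\Gc_y$ on a thickened category $\Oc$, attached to a point $y$ of weight $\lambda$. Such functors were introduced in \cite[\S5.2]{bhs3} and \cite{hhs}. It sends the Verma module $M(w\cdot\lambda)$ to the dual of the space of generalised eigenforms at the companion point $w\cdot y$.

The second is a necessary condition for smoothness (Proposition \ref{propCriterion}). Let $\alpha\neq\beta$ be positive roots such that $M(s_\beta\cdot\lambda)\subseteq M(s_\alpha\cdot\lambda)\subsetneq M(\lambda)$, and suppose that $\Gc_y$ does not kill $M(\lambda)/M(s_\alpha\cdot\lambda)$. We prove that if $y$ is smooth, then $m(y)>m(s_\beta\cdot y)$.

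The third is the choice of $\alpha$ and $\beta$. We take $(s_\alpha,s_\beta)$ to be a bad pair, which in type $A_3$ is the pair $([1324],[4231])$ of \cite{mow}. The inclusion of Verma modules then does not deform. This forces the simple quotient of $M(s_\beta\cdot\lambda)$ to occur a second time in $M(\lambda)$, outside $M(s_\alpha\cdot\lambda)$. As a result, the condition above applies whenever $s_\beta\cdot y$ has small slope. If moreover $s_\beta\cdot y$ lies on a component of maximal multiplicity, then $y$ cannot be smooth.

The same condition gives, for all groups, an analogue of the result of \cite[\S5.4]{bhs3} on classical points. The proof in \emph{loc.\ cit.}\ relies on patching and on $p$-adic Hodge theory, and neither is needed here.

\begin{ithm}[Theorem \ref{thmClassical}]
Let $y\in Y$ be a classical point with a companion point $w\cdot y$, where $w$ is not a product of distinct simple reflections. If $y$ lies on a component of generic multiplicity one, then $y$ is singular.
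\end{ithm}

\subsubsection*{Multiplicities on the local model}

We next estimate the size of the singularities for $\GL_n$. Put
\[
	a=\lfloor n/2\rfloor,\qquad b=\lceil n/2\rceil,\qquad \mu_n=\frac{2^{ab}}{n!},
\]
and let $v$ be the longest element of $\Sc_a\times\Sc_b\subseteq\Sc_n$. Let $K/\Q_p$ be finite and let $\Xtri(\bar r)$ be the trianguline variety of an $n$-dimensional mod $p$ representation $\bar r$ of $\mathrm{Gal}(\overline K/K)$. In \cite{bhs3}, a tuple of permutations $w_x$ is attached to each generic point $x$ with regular integral weights. It is also shown there that $\Xtri(\bar r)$ is normal and Cohen-Macaulay at $x$, by means of a local model which resembles a Schubert variety. Schubert varieties moreover have rational singularities. This property fails for the trianguline variety.

\begin{ithm}[Theorem \ref{thmTri}]\label{ithmTri}
Let $x\in\Xtri(\bar r)$ be generic and strictly dominant. Assume that $w_x=(v,\ldots,v)$, or that $x$ is de Rham and $w_x\preceq(v,\ldots,v)$. Then the Hilbert-Samuel multiplicity of $\Xtri(\bar r)$ at $x$ is at least $\mu_n^{[K:\Q_p]}$. If $n\geq40$, the singularity at $x$ is not rational.
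\end{ithm}

To prove this, we show that a transversal slice to the union of all the local models is a complete intersection of $ab$ quadrics. The result of \cite{mow} on good pairs implies that the dominant component has the largest degree. We conclude with the bound of Huneke-Watanabe \cite{hw} on the multiplicity of a rational singularity. These singularities too cannot be avoided globally.

\begin{ithm}[Theorem \ref{thmGlobal}]\label{ithmGlobal}
In the unitary setting, assume the Taylor-Wiles hypotheses of \S\ref{ssecGlobal}. Then $Y(U^p,\bar\rho)$ has infinitely many points of multiplicity at least $\mu_n^{[F^+:\Q]}$. If $n\geq40$, infinitely many of its singularities are not rational.
\end{ithm}

We mention what is not proved here. The method gives no singular points when all simple factors have rank at most $2$, so it says nothing about the eigencurve. We verify the boundedness of multiplicities only in the unitary setting. The points of Theorems \ref{ithmMain} and \ref{ithmGlobal} are not claimed to be classical, and we have not tried to optimise the number $40$.

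\subsubsection*{Notation}

The coefficient field $L$ is a finite extension of $\Q_p$, which we enlarge so that the points under discussion are $L$-rational. A point is \emph{singular} if its local ring is not regular.

In \S\ref{secO} and \S\ref{secSing}, $G$ is the group of $\Q_p$-points of a quasi-split connected reductive group which splits over $L$, and $B=TN$ is a Borel subgroup. The Lie algebras $\g,\bb,\tf,\nn$ are taken over $L$, and $\nn^-$ is opposite to $\nn$. We write $\Phi\supset\Phi_+$ for the absolute roots and the positive ones, $Q\subseteq X^*(T)$ for the root lattice, $(W,\preceq)$ for the Weyl group with its Bruhat order, and $d=\dim\tf$. If $\varrho$ is the half sum of the positive roots, $\lambda\in\tf^*$ and $\gamma\in\Phi_+$, we put
\[
	w\cdot\lambda=w(\lambda+\varrho)-\varrho,\qquad k_\gamma(\lambda)=\langle\lambda+\varrho,\gamma^\vee\rangle .
\]
The Verma module of highest weight $\lambda$ is $M(\lambda)$ and its simple quotient is $L(\lambda)$. When $k_\gamma(\lambda)\in\Z_{>0}$, there is a unique submodule of $M(\lambda)$ isomorphic to $M(s_\gamma\cdot\lambda)$. Our reference for these modules is \cite{hum}.

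We write $T_0$ for the maximal compact subgroup of $T$, and $\widehat T$, $\Wc$ for the rigid spaces of continuous characters of $T$, $T_0$. The derivative $\Wc\to\tf^*$ is \'etale. We fix a compact open subgroup $N_0\subset N$ normalised by $T_0$, put $T^+=\{t\in T\mid tN_0t^{-1}\subseteq N_0\}$, and fix $z\in T^+$ such that $|\gamma(z)|<1$ for all $\gamma\in\Phi_+$.

\section{Eigenvarieties and Verma modules}\label{secO}

In this section we recall the properties of eigenvarieties that we need. We then attach to each integral root a submodule of the completed stalk of the sheaf of overconvergent forms.

\subsection{Recollections on eigenvarieties}\label{ssecRecall}

Let $\Pi$ be an admissible unitary $L$-Banach representation of $G$ whose restriction to some compact open subgroup $H$ is isomorphic to $C(H,L)^{\oplus s}$. Let $\TT$ be a commutative $L$-algebra of continuous $G$-endomorphisms of $\Pi$. In the situation of the introduction, $G=\mathbf G(\Q_p)$ and $\Pi$ is the space of continuous functions on $\mathbf G(\Q)\backslash\mathbf G(\mathbb A_f)/U^p$, or the direct summand of it which belongs to one residual eigensystem.

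Let $V$ be the space of locally analytic vectors of $\Pi$. The algebra $\mathcal H=\TT\otimes_LL[T^+]$ acts on $V^{N_0}$, with $t\in T^+$ acting by
\[
	U_t=[N_0:tN_0t^{-1}]^{-1}\sum_{u\in N_0/tN_0t^{-1}}ut .
\]
The dual of Emerton's Jacquet module $J_B(V)$ defines a coherent sheaf on $\widehat T$. The \emph{eigenvariety} $Y$ is the relative spectrum of the algebra of endomorphisms of this sheaf generated by $\TT$. It is finite over $\widehat T$ and carries a faithful coherent module $\M$. Its points are certain pairs $y=(\delta,\phi)$ formed of characters of $T$ and of $\TT$. The \emph{weight} of such a pair is the derivative $\lambda\in\tf^*$ of $\delta$.

We use the following standard facts. For the first three, see \cite[\S4.2]{em1}, \cite[\S2.3]{em2}, \cite[\S6.4]{che}, \cite[\S3]{loe} and \cite[\S3.3, \S5]{bhs1}.
\begin{enumerate}[label=(E\arabic*)]
\item\label{E1}
Each point of $Y$ has an affinoid neighbourhood which is finite over a connected affinoid open $\Omega\subset\Wc$ and on which $\M$ is a finite projective $\Oc(\Omega)$-module. In particular $Y$ is equidimensional of dimension $d$. Each irreducible component of $Y$ has Zariski-open image in $\Wc$.
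\item\label{E2}
The completed stalk $\widehat\M_y$ is dual to the generalised eigenspace of $\mathcal H$ in $V^{N_0}$ for the eigensystem $y$.
\item\label{E3}
Let $c\in L^\times$. Every eigenspace of $T_0$ in $V^{N_0}$ is the direct sum of a finite-dimensional subspace on which $U_z-c$ is nilpotent and a subspace on which $U_z-c$ is bijective. (This is the Riesz decomposition of the overconvergent forms of a fixed weight.)
\item\label{E4}
The functor $\Hom_\g(-,V)$ is exact on finitely generated $U(\g)$-modules.
\end{enumerate}
For \ref{E4}, see \cite[\S5.2]{bhs3}. It only involves the restriction of $V$ to $H$: the space $\Hom_\g(M,V)$ is dual to $s$ copies of the coadmissible module $D(H)\otimes_{U(\g)}M$, and the distribution algebra $D(H)$ is the limit of Banach algebras which are flat over $U(\g)$.

For a pair $y=(\delta,\phi)$, let $m(y)$ be the dimension of the $y$-eigenspace of $\mathcal H$ in $V^{N_0}$. Thus $m(y)=0$ if $y\notin Y$, and otherwise $m(y)$ is the dimension of the fibre of $\M$ at $y$.

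\begin{dfn}
The \emph{generic multiplicity} of an irreducible component $Y'$ of $Y$ is $m(Y')=\min_{y\in Y'}m(y)$. We say that $Y$ has \emph{bounded multiplicities} if these integers are bounded.
\end{dfn}

By \ref{E1}, $\M$ is a maximal Cohen-Macaulay module, so it is free near every smooth point. By semicontinuity of $m$ we get
\begin{equation}\label{eqSmoothMult}
	m(y)=m(Y')\quad\text{if $y$ is a smooth point of $Y$ on the component $Y'$.}
\end{equation}

For $\nu\in Q$ we write $y+\nu$ for the pair $(\delta\nu,\phi)$. If $y$ has weight $\lambda$ and $w\cdot\lambda-\lambda\in Q$, we write $w\cdot y=y+(w\cdot\lambda-\lambda)$.

\begin{lem}\label{lemSlope}
Let $Z$ be an affinoid subspace of $Y$. There is an integer $k_Z\geq1$ such that $y-\nu\notin Y$ whenever $y\in Z$ and $\nu$ is a sum of at least $k_Z$ positive roots.
\end{lem}

\begin{proof}
The operator $U_z$ is bounded on $\Pi^{N_0}$, so $|\delta(z)|$ is bounded above on $Y$. On $Z$ it is bounded below by a positive constant. Finally $|\nu(z)|\leq\epsilon^k$ if $\nu$ is a sum of at least $k$ positive roots, where $\epsilon=\max_{\gamma\in\Phi_+}|\gamma(z)|<1$.
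\end{proof}

\begin{lem}\label{lemWeights}
Let $Y'$ be a non-empty Zariski-open subset of an irreducible component of $Y$. There is an affinoid $Z\subseteq Y'$, finite and surjective over an affinoid open $\Omega\subset\Wc$, with the following property. For all $w\in W$ and $k\geq1$, there is a point of $\Omega$ with derivative $w\cdot\lambda$, where $\lambda\in X^*(T)$ and $k_\gamma(\lambda)\geq k$ for all $\gamma\in\Phi_+$.
\end{lem}

\begin{proof}
An affinoid neighbourhood of a character $\chi\in\Wc$ contains $\chi\nu$ for all $\nu$ in a subgroup of finite index of $X^*(T)$. If the neighbourhood is connected, these characters are Zariski-dense in it. Every component of $\Wc$ contains a character of finite order. By \ref{E1}, the closure of $Y'$ therefore contains a point above a locally algebraic character. It then contains an irreducible affinoid $Z_1$ which is finite and surjective over a connected neighbourhood $\Omega_1$ of this character.

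The image of $Z_1\setminus Y'$ is a proper Zariski-closed subset of $\Omega_1$. Choose a locally algebraic character $\chi$ and an affinoid neighbourhood $\Omega$ of $\chi$ in the complement, and let $Z$ be the preimage of $\Omega$ in $Z_1$. The required points of $\Omega$ are the $\chi\nu$ with $\nu$ deep in the appropriate Weyl chamber.
\end{proof}

\subsection{An exact functor}

The following construction is that of \cite[\S5.2]{bhs3} and \cite[\S3]{hhs}. We include the argument because we use it at non-integral weights.

Let $y=(\delta,\phi)$ be a pair of weight $\lambda$, not necessarily in $Y$. Let $(S,\m_S)$ be the completion of $U(\tf)$ at $\lambda$. It is also the completed local ring of $\Wc$ at $\delta|_{T_0}$. Put
\[
	A=\widehat\Oc_{Y,y},\qquad P=\widehat\M_y ,
\]
both being zero if $y\notin Y$. By \ref{E1}, $A$ is finite over $S$ and $P$ is finite free over $S$. The image of $\mathcal H$ in $A$ is dense, so every $\mathcal H$-submodule of an $A$-module of finite length is an $A$-submodule.

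Let $\Oc^\infty_\lambda$ be the category of finitely generated $U(\g)$-modules which are locally $\bb$-finite and whose generalised weights lie in $\lambda+Q$. Its objects have finite length.

\begin{prop}\label{propFunctor}
There is an exact covariant functor $\Gc_y$ from $\Oc^\infty_\lambda$ to finite-dimensional $\mathcal H$-modules supported at $y$, with the following properties.
\begin{enumerate}[label=\emph{(\arabic*)},ref=(\arabic*)]
\item\label{itemVerma}
For $\nu\in Q$, the minimal number of generators of $\Gc_y(M(\lambda+\nu))$ is $m(y+\nu)$. In particular this module is non-zero if and only if $y+\nu\in Y$.
\item\label{itemDeformed}
For every artinian quotient $R$ of $S$, we have $\Gc_y(U(\g)\otimes_{U(\bb)}R)=P\otimes_SR$, compatibly with the actions of $R$ and with change of $R$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $M\in\Oc^\infty_\lambda$. We let $N$ act on $M$ by exponentiation, and $t\in T$ act by $\nu(t)$ on the generalised weight space of weight $\lambda+\nu$. This action of $B$ is compatible with the adjoint action on $\g$. Hence $B$ acts on $\Hom_\g(M,V)$ by conjugation, and this action is locally analytic. Its derivative is zero on $\nn$, and an element $h\in\tf$ acts by $\lambda(h)$ plus a nilpotent operator. So $N_0$ acts smoothly and $T_0$ acts locally finitely. Let $E(M)$ be the generalised $\delta|_{T_0}$-eigenspace in $\Hom_\g(M,V)^{N_0}$. It is an $\mathcal H$-module, and $E$ is exact by \ref{E4}.

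Evaluation at a highest weight vector identifies $E(M(\lambda+\nu))$ with the $\delta\nu|_{T_0}$-eigenspace in $V^{N_0}$, in such a way that $U_t$ corresponds to $\nu(t)^{-1}U_t$.

Put $X=U_z-\delta(z)$, and call $M$ \emph{admissible} if $E(M)\to E(M)[X^{-1}]$ is surjective with finite-dimensional kernel. Verma modules are admissible by \ref{E3}. By the snake lemma, extensions of admissible modules are admissible, and so is the quotient of an admissible module by an admissible submodule. By induction on the highest weight within a linkage class, all simple objects are admissible, hence all objects are. The snake lemma now shows that $M\mapsto E(M)[X^\infty]$ is exact, with finite-dimensional values.

We define $\Gc_y(M)$ to be the dual of the generalised $y$-eigenspace in $E(M)[X^\infty]$. Property \ref{itemVerma} follows from the description of $E(M(\lambda+\nu))$. For \ref{itemDeformed}, evaluation at $1\otimes1$ identifies the $N_0$-invariants in $\Hom_\g(U(\g)\otimes_{U(\bb)}R,V)$ with the vectors of $V^{N_0}$ killed by $\ker(U(\tf)\to R)$, and we apply \ref{E2}.
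\end{proof}

\subsection{The submodule attached to a root}

For $\gamma\in\Phi_+$, put $h_\gamma=\gamma^\vee-\lambda(\gamma^\vee)\in\m_S$.

\begin{lem}\label{lemTheta}
Assume that $k=k_\gamma(\lambda)$ is a positive integer. There is an $A$-submodule $P_\gamma$ with $h_\gamma P\subseteq P_\gamma\subseteq P$ such that:
\begin{enumerate}[label=\emph{(\arabic*)},ref=(\arabic*)]
\item\label{itemFree}
$P/P_\gamma$ is free over $S/h_\gamma S$;
\item\label{itemImage}
the image of $P_\gamma$ in $P/\m_SP=\Gc_y(M(\lambda))$ is $\Gc_y(M(s_\gamma\cdot\lambda))$.
\end{enumerate}
\end{lem}

\begin{proof}
By Shapovalov's theorem \cite[\S4.12]{hum}, there is an element $\theta\in U(\nn^-)U(\tf)$ of weight $-k\gamma$ such that $[\nn,\theta]\subseteq U(\g)h_\gamma+U(\g)\nn$, and whose specialisation in $U(\nn^-)$ at any point of $\tf^*$ is non-zero.

For $j\geq1$, let $R_j=S/(h_\gamma S+\m_S^j)$ and $M_j=U(\g)\otimes_{U(\bb)}R_j=U(\nn^-)\otimes_LR_j$. The vector $\theta\otimes1\in M_j$ is killed by $\nn$. The submodule it generates is therefore the image of right multiplication by $\theta$ on $U(\nn^-)\otimes_LR_j$. This map is injective modulo $\m_S$, because $U(\nn^-)$ is a domain. Hence its cokernel $C_j$ is flat over $R_j$. Moreover $C_{j+1}\otimes_{R_{j+1}}R_j=C_j$ and $C_1=M(\lambda)/M(s_\gamma\cdot\lambda)$.

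An exact functor commutes with tensor products by finite $R_j$-modules, and so preserves flatness. Thus the $\Gc_y(C_j)$ form a compatible system of quotients of the $A$-modules $P\otimes_SR_j$, and $\Gc_y(C_j)$ is free over $R_j$. We take for $P_\gamma$ the kernel of the surjection $P\to\varprojlim_j\Gc_y(C_j)$.
\end{proof}

\section{Singular points attached to bad pairs}\label{secSing}

We establish a necessary condition for smoothness, and we use a bad pair to produce points which violate it.

\subsection{A necessary condition for smoothness}

\begin{prop}\label{propCriterion}
Let $y\in Y$ have weight $\lambda$. Let $\alpha\neq\beta$ be positive roots such that $k_\alpha(\lambda)$ and $k_\beta(\lambda)$ are positive integers. Assume that:
\begin{enumerate}[label=\emph{(\roman*)},ref=(\roman*)]
\item\label{itemIncl}
$M(s_\beta\cdot\lambda)\subseteq M(s_\alpha\cdot\lambda)$ inside $M(\lambda)$;
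\item\label{itemNonzero}
$\Gc_y\big(M(\lambda)/M(s_\alpha\cdot\lambda)\big)\neq0$.
\end{enumerate}
If $y$ is a smooth point of $Y$, then $m(s_\beta\cdot y)<m(y)$.
\end{prop}

\begin{proof}
Suppose that $A$ is regular and that $m(s_\beta\cdot y)\geq m$, where $m=m(y)$. By Lemma \ref{lemTheta}\ref{itemFree}, the $S$-module $P/P_\beta$ has projective dimension at most one, so $P_\beta$ is free over $S$. Thus $P$ and $P_\beta$ are maximal Cohen-Macaulay modules over the regular ring $A$, and they are free. The rank of $P$ is $m$. So is the rank of $P_\beta$, because $h_\beta P\subseteq P_\beta\subseteq P$.

By Lemma \ref{lemTheta}\ref{itemImage}, $P_\beta$ surjects onto $\Gc_y(M(s_\beta\cdot\lambda))$, which needs at least $m$ generators. The kernel of this surjection is therefore contained in $\m_AP_\beta$. This kernel contains $h_\beta P$, so
\begin{equation}\label{eqSmall}
	h_\beta P\subseteq\m_AP_\beta .
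\end{equation}

The coroots $\alpha^\vee$ and $\beta^\vee$ are linearly independent. Complete $h_\alpha,h_\beta$ to a regular system of parameters $h_\alpha,h_\beta,t_3,\ldots,t_d$ of $S$, and put $I=(t_3,\ldots,t_d)$. By \ref{itemIncl}, Lemma \ref{lemTheta}\ref{itemImage} and \eqref{eqSmall},
\[
	P_\beta\subseteq P_\alpha+\m_SP=P_\alpha+IP+h_\beta P\subseteq P_\alpha+IP+\m_AP_\beta .
\]
Nakayama's lemma, applied to the image of $P_\beta$ in $P/(P_\alpha+IP)$, gives $P_\beta\subseteq P_\alpha+IP$. In particular $h_\beta$ kills $P/(P_\alpha+IP)$. This module is free over $S/(h_\alpha S+I)=L[[h_\beta]]$, so it is zero. But it surjects onto $\Gc_y(M(\lambda)/M(s_\alpha\cdot\lambda))$, which contradicts \ref{itemNonzero}.
\end{proof}

A point $y$ of weight $\lambda$ is \emph{classical} if $\lambda\in X^*(T)$ is dominant and $\Gc_y(L(\lambda))\neq0$. This means that $y$ occurs in the Jacquet module of the locally algebraic vectors of $\Pi$.

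\begin{thm}\label{thmClassical}
Let $y$ be a classical point. Assume that $w\cdot y\in Y$ for some $w\in W$ which is not a product of distinct simple reflections. If $y$ lies on a component of generic multiplicity one, then $y$ is singular.
\end{thm}

\begin{proof}
In a reduced word for $w$, choose two successive occurrences of the same letter $s_\alpha$. Since the word is reduced, some letter $s_\gamma$ between them does not commute with $s_\alpha$. Put $\beta=s_\alpha(\gamma)$, so that $s_\alpha\prec s_\beta=s_\alpha s_\gamma s_\alpha\preceq w$. Then
\[
	M(w\cdot\lambda)\subseteq M(s_\beta\cdot\lambda)\subseteq M(s_\alpha\cdot\lambda).
\]
By exactness of $\Gc_y$, the first inclusion gives $m(s_\beta\cdot y)\geq1$. The second is condition \ref{itemIncl} of Proposition \ref{propCriterion}. Condition \ref{itemNonzero} holds because $L(\lambda)$ is a quotient of $M(\lambda)/M(s_\alpha\cdot\lambda)$. If $y$ were smooth we would get $m(y)\geq2$, contrary to \eqref{eqSmoothMult}.
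\end{proof}

\subsection{A bad pair of reflections}\label{ssecBad}

Assume that $\Phi$ has an irreducible component of rank at least $3$. Choose three simple roots which form a connected subdiagram of the Dynkin diagram. They generate a subsystem $\Phi_0$ of type $A_3$, $B_3$ or $C_3$, with Weyl group $W_0$. In the usual coordinates, we define $\alpha,\beta\in\Phi_0$ by
\[
\begin{array}{c|ccc}
 & A_3 & B_3 & C_3\\ \hline
\alpha & e_2-e_3 & e_3 & 2e_3\\
\beta & e_1-e_4 & e_1+e_2 & e_1+e_2
\end{array}
\]
In each case $\alpha$ is simple and occurs in the expansion of $\beta$ in simple roots, so $s_\alpha\prec s_\beta$. Moreover, the only roots in the plane spanned by $\alpha$ and $\beta$ are $\pm\alpha$ and $\pm\beta$.

\begin{rem}
In \cite{mow}, a pair $w'\preceq w$ is called good if one can ascend from $w'$ to $w$ in the Bruhat order using only reflections whose roots lie in the image of $ww'^{-1}-1$. Otherwise it is called bad. For $(s_\alpha,s_\beta)$ the available reflections are $s_\alpha$ and $s_\beta$, and $s_\alpha s_\beta\succ s_\beta$. So this pair is bad. The next lemma is the form that this takes in category $\Oc$.
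\end{rem}

We write $M_0(\mu)$ and $L_0(\mu)$ for the Verma modules and the simple modules of the standard Levi subalgebra with root system $\Phi_0$. Parabolic induction to $\g$ is denoted by $\Ind$. It is exact, and $\Ind M_0(\mu)=M(\mu)$.

\begin{lem}\label{lemBad}
Let $\lambda\in\tf^*$ be such that $k_\gamma(\lambda)\in\Z_{>0}$ for all $\gamma\in\Phi_0\cap\Phi_+$. Then $M_0(s_\beta\cdot\lambda)\subseteq M_0(s_\alpha\cdot\lambda)$, and $L_0(s_\beta\cdot\lambda)$ is a subquotient of $M_0(\lambda)/M_0(s_\alpha\cdot\lambda)$.
\end{lem}

\begin{proof}
The inclusion follows from $s_\alpha\prec s_\beta$ and Verma's theorem \cite[\S4.6]{hum}.

Choose $\eta\in X^*(T)$ which vanishes on $\alpha^\vee$ and $\beta^\vee$ and on no other positive coroot of $\Phi_0$. Put $\lambda_t=\lambda+t\eta$. The integers $k_\alpha=k_\alpha(\lambda_t)$ and $k_\beta=k_\beta(\lambda_t)$ do not depend on $t$. Let $\nn_0^-$ be the negative nilpotent part of the Levi subalgebra and let $f_\alpha\in\nn_0^-$ be a root vector for $-\alpha$. As $\alpha$ is simple, the modules
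\[
	C_t=M_0(\lambda_t)/M_0(s_\alpha\cdot\lambda_t)
\]
all have the same underlying space $U(\nn_0^-)/U(\nn_0^-)f_\alpha^{k_\alpha}$, and the action depends polynomially on $t$. The existence of a highest weight vector of weight $\lambda_t-k_\beta\beta$ in $C_t$ is the non-injectivity of a linear map between fixed finite-dimensional spaces. It is thus a Zariski-closed condition on $t$.

For infinitely many $t\in\Q$, the only roots of $\Phi_0$ integral for $\lambda_t$ are $\pm\alpha$ and $\pm\beta$. The difference $s_\alpha\cdot\lambda_t-s_\beta\cdot\lambda_t=k_\beta\beta-k_\alpha\alpha$ is not a non-negative combination of $\alpha$ and $\beta$. For such $t$, the theorem of Bernstein-Gelfand-Gelfand \cite[\S5.1]{hum} gives $M_0(s_\beta\cdot\lambda_t)\not\subseteq M_0(s_\alpha\cdot\lambda_t)$, so $C_t$ has a highest weight vector of weight $s_\beta\cdot\lambda_t$. The same then holds for $t=0$.
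\end{proof}

\subsection{Existence of singular points}

The \emph{slope} of a point $(\delta,\phi)$ is the valuation of $\delta(z)$.

\begin{thm}\label{thmMain}
Let $\Pi$ and $\TT$ be as in \S\ref{ssecRecall}. Assume that $\Phi$ has an irreducible component of rank at least $3$, that $Y\neq\emptyset$ and that $Y$ has bounded multiplicities. Then the singular locus of $Y$ has dimension at least $d-3$ and contains points of arbitrarily large slope.
\end{thm}

\begin{proof}
We keep the notation of \S\ref{ssecBad}.

\emph{Step 1: choice of the points.} Let $Y'$ be an irreducible component for which $m(Y')$ is maximal. Let $Z\subseteq Y'$ and $\Omega$ be given by Lemma \ref{lemWeights}, and let $k\geq k_Z$. Choose a point of $\Omega$ with derivative $s_\beta\cdot\lambda_0$, where $\lambda_0\in X^*(T)$ and $k_\gamma(\lambda_0)\geq k$ for all $\gamma\in\Phi_+$. Let $Z_0\subseteq Z$ be the locus where the weight agrees with $s_\beta\cdot\lambda_0$ on the three simple coroots of $\Phi_0$. It is non-empty of dimension $d-3$. For $y'\in Z_0$, put
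\[
	y=y'+k_\beta(\lambda_0)\beta
\]
and let $\lambda$ be the weight of $y$. Then $k_\gamma(\lambda)=k_\gamma(\lambda_0)$ for $\gamma\in\Phi_0\cap\Phi_+$, and $y'=s_\beta\cdot y$. We show that $y$ is a singular point of $Y$.

\emph{Step 2: a non-vanishing.} Since $y'\in Y$, we have $\Gc_y(M(s_\beta\cdot\lambda))\neq0$. By exactness $\Gc_y(M(\lambda))\neq0$, so $y\in Y$.

Let $w\in W_0$ with $w\succ s_\beta$. Each step in a Bruhat chain from $s_\beta$ to $w$ lowers the weight by at least $k$ times a positive root. So $s_\beta\cdot\lambda-w\cdot\lambda$ is a sum of at least $k$ positive roots, and $w\cdot y\notin Y$ by Lemma \ref{lemSlope}. Hence $\Gc_y$ kills $M(w\cdot\lambda)$ and its quotient $\Ind L_0(w\cdot\lambda)$. Apart from $L_0(s_\beta\cdot\lambda)$, all composition factors of $M_0(s_\beta\cdot\lambda)$ are of the form $L_0(w\cdot\lambda)$ with $w\succ s_\beta$. Therefore
\begin{equation}\label{eqNonzero}
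	\Gc_y\big(\Ind L_0(s_\beta\cdot\lambda)\big)\neq0 .
\end{equation}

\emph{Step 3: the point $y$ is singular.} Apply $\Ind$ to Lemma \ref{lemBad}. Its first assertion gives condition \ref{itemIncl} of Proposition \ref{propCriterion}. Its second assertion and \eqref{eqNonzero} give condition \ref{itemNonzero}. If $y$ were a smooth point, lying on a component $Y''$, then \eqref{eqSmoothMult} and Proposition \ref{propCriterion} would give
\[
	m(Y'')=m(y)>m(y')\geq m(Y').
\]
This contradicts the choice of $Y'$.

\emph{Step 4: conclusion.} The map $Y\to\widehat T$ is finite. The image of the singular locus is thus a Zariski-closed subset of $\widehat T$ of the same dimension. It contains a translate of the image of $Z_0$, so this dimension is at least $d-3$. The slope of $y$ is the slope of $y'$, which is bounded on $Z$, plus $k_\beta(\lambda_0)$ times the valuation of $\beta(z)$. It tends to infinity with $k$.
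\end{proof}

\begin{rem}
Boundedness is used only for the final contradiction in Step 3. Without it, the argument applies to any component $Y'$, and shows that each of the points $y$ is singular or satisfies $m(y)>m(y')\geq1$.
\end{rem}

\subsection{Bounded multiplicities}

We return to the case where $\Pi$ comes from a group $\mathbf G$ which is compact at infinity, and we fix an isomorphism $\overline\Q_p\simeq\mathbb C$.

\begin{prop}\label{propBounded}
Assume that there is a constant $C$ with the following property. Among the automorphic representations which contribute to $\Pi$, at most $C$, counted with multiplicity, have a given archimedean component and a given eigensystem for $\TT$. Then $Y$ has bounded multiplicities.
\end{prop}

\begin{proof}
Let $Y'$ be an irreducible component. By Lemma \ref{lemWeights} with $w=1$ and Lemma \ref{lemSlope}, it contains a point $y=(\delta,\phi)$ of dominant weight $\lambda\in X^*(T)$ such that $s_\gamma\cdot y\notin Y$ for all simple roots $\gamma$. Then $\Gc_y(M(\lambda))=\Gc_y(L(\lambda))$. So $m(y)$ is at most the dimension of the Jacquet module of the smooth representation $\Hom_\g(L(\lambda),V)[\phi]$.

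This representation is contained in a sum of at most $C$ representations $\pi_p\otimes(\pi^{p,\infty})^{U^p}$ with $\pi$ automorphic, see \cite[\S3.2]{em2}. The Jacquet module of the irreducible representation $\pi_p$ has dimension at most $|W|$. The group $U^p$ is hyperspecial at almost all places, so $\dim(\pi^{p,\infty})^{U^p}$ is bounded in terms of $U^p$ by Bernstein's uniform admissibility theorem \cite{bern}. This bounds $m(y)$, and hence $m(Y')$, independently of $Y'$.
\end{proof}

\begin{cor}\label{corUnitary}
In the unitary setting with $n\geq4$, the singular locus of $Y(U^p,\bar\rho)$ has codimension at most $3$ and contains points of arbitrarily large slope.
\end{cor}

\begin{proof}
Let $\pi$ contribute to $\Pi$. Its base change to $\GL_n$ over $F$ is cuspidal because $\bar\rho$ is absolutely irreducible. This base change is determined by the Hecke eigensystem. It determines $\pi$ at all finite places, since $\pi$ is spherical at the inert ones. Moreover $\pi$ has multiplicity one. For these facts see \cite[Cor.\ 5.3, Th.\ 5.4, Th.\ 5.9]{lab}. So Proposition \ref{propBounded} applies with $C=1$, and we conclude by Theorem \ref{thmMain}.
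\end{proof}

\section{Multiplicities on the local model}\label{secModel}

In this section we prove Theorems \ref{ithmTri} and \ref{ithmGlobal}. The letters $G$, $B$, $T$ now denote the algebraic group $\GL_n$ over $L$ and its subgroups of upper triangular and diagonal matrices, and $w_0$ is the longest element of $\Sc_n$. We use $a$, $b$, $v$ and $\mu_n$ as in the introduction. For a noetherian local ring $R$, we write $e(R)$ for its Hilbert-Samuel multiplicity and $c(R)=\dim\m_R/\m_R^2-\dim R$ for its embedding codimension.

\subsection{Explicit equations for a slice}

Consider the scheme
\[
	\Xt=\{(gB,\psi)\in G/B\times\bb\mid\Ad(g^{-1})\psi\in\bb\},
\]
and let $\kappa\colon\Xt\to\tf$ send a point to the diagonal part of $\psi$. Let $\Vt_w$ be the part of $\Xt$ above $BwB/B$ and let $\Xt_w$ be its closure. The local models of \cite{bhs3} are the varieties $X_w=G\times^B\Xt_w$. We use the following facts.
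\begin{enumerate}[label=(X\arabic*)]
\item\label{X1}
$\Xt$ is reduced and its irreducible components are the $\Xt_w$. They are normal and Cohen-Macaulay of dimension $\dim\bb$ (\cite{br}, \cite[\S2.2, \S2.3]{bhs3}).
\item\label{X2}
$\Vt_w$ is a vector bundle over $BwB/B$, and $\kappa$ is linear and surjective on its fibres (\cite[\S2.2]{bhs3}).
\item\label{X3}
$\Xt_w\cap\Vt_{w'}$ is empty unless $w'\preceq w$. In that case it is contained, as a set, in $\Vt_{w'}\cap\kappa^{-1}(\tf^{ww'^{-1}})$ (\cite[Lemma 2.3.4]{bhs3}). Equality holds for good pairs, in particular when $ww'^{-1}$ is a reflection (\cite[Theorem 4.1]{mow}).
\end{enumerate}

Let $\mathbf P\supseteq B$ be the parabolic subgroup with Levi factor $\GL_a\times\GL_b$, and let $\nn_{\mathbf P}$ be the nilradical of its Lie algebra. Put
\[
	\Zc=\mathbf P/B\times\nn_{\mathbf P}\subset\Xt .
\]
We have $\bb\cap\Ad(v)\bb=\tf\oplus\nn_{\mathbf P}$, so $\Zc$ is the closure of $\Vt_v\cap\kappa^{-1}(0)$. It also contains all points $(gB,0)$ with $gB\in Bw'B/B$ and $w'\preceq v$. Let $\mathbb K$ be the function field of $\Zc$.

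\begin{prop}\label{propSlice}
The local ring of $\Xt$ at the generic point of $\Zc$ is the localisation at the origin of a graded ring
\[
	R=\mathbb K[x_{ij},s_l]/(q_{ij}),\qquad 1\leq i\leq b,\quad1\leq j\leq a,\quad1\leq l\leq n .
\]
Here the variables have degree one and the $q_{ij}$ form a regular sequence of $ab$ quadrics. The $s_l$ are the coordinates of $\kappa$, and they form a system of parameters of $R$.
\end{prop}

\begin{proof}
Let $U_0$ be the group of unipotent upper triangular matrices in $\GL_a\times\GL_b$. For a $b\times a$ matrix $x$, put $u(x)=\left(\begin{smallmatrix}1&0\\x&1\end{smallmatrix}\right)$. The map $(\ell,x)\mapsto\ell u(x)vB$, with $\ell\in U_0$, is an open immersion into $G/B$. Using the action of $U_0\subset B$, we identify the part of $\Xt$ above its image with $U_0\times\mathcal U$, where $\mathcal U$ is the scheme of pairs $(x,\psi)$ with $\psi\in\bb$ and $u(x)^{-1}\psi u(x)\in\Ad(v)\bb$.

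Write $\psi=\left(\begin{smallmatrix}\psi_1&\varphi\\0&\psi_2\end{smallmatrix}\right)$, where $\psi_1$ and $\psi_2$ are upper triangular with diagonal entries $s_1,\ldots,s_n$. Then
\[
	u(x)^{-1}\psi u(x)=\begin{pmatrix}\psi_1+\varphi x&\varphi\\ \psi_2x-x\psi_1-x\varphi x&\psi_2-x\varphi\end{pmatrix}.
\]
This matrix lies in $\Ad(v)\bb$ if and only if its two diagonal blocks are lower triangular and its lower left block is zero. The first condition says that the entries of $\psi_1$ and $\psi_2$ above the diagonal are those of $-\varphi x$ and $x\varphi$. We use it to eliminate these entries. The remaining equations are the $ab$ entries $q_{ij}$ of
\[
	\psi_2x-x\psi_1-x\varphi x ,
\]
and they are homogeneous of degree two in $(x,s)$ with coefficients in $L[\varphi]$.

So $\mathcal U$ is cut out by $ab$ equations in the affine space of dimension $2ab+n$ with coordinates $(\varphi,x,s)$. By \ref{X1} it has pure dimension $\dim\bb-\dim U_0=ab+n$. It is thus a complete intersection. In this chart $\Zc$ is given by $x=0$ and $s=0$, so $\mathbb K=L(\ell,\varphi)$ and the local ring is as stated. By \ref{X2}, $\kappa^{-1}(0)$ has dimension $\binom n2=\dim\Zc$. Hence $R/(s_1,\ldots,s_n)$ is artinian.
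\end{proof}

\subsection{Comparison of the components}

Let $R_w$ be the quotient of $R$ defined by $\Xt_w$. It is either zero or a graded Cohen-Macaulay domain of dimension $n$. Since the $s_l$ are linear parameters, the multiplicity of $R_w$ at the origin is
\[
	e_w=\dim_{\mathbb K}R_w/(s_1,\ldots,s_n).
\]
The ring $R$ is reduced, so B\'ezout's theorem gives
\begin{equation}\label{eqBezout}
	\sum_{w\in\Sc_n}e_w=2^{ab}.
\end{equation}

\begin{lem}\label{lemMonotone}
Let $\gamma$ be a simple root such that $s_\gamma w\succ w$. Then $e_w\leq e_{s_\gamma w}$.
\end{lem}

\begin{proof}
Let $D\subset\Xt_w$ be the divisor defined by $\gamma\circ\kappa$. It is Cohen-Macaulay of pure dimension $\dim\bb-1$. By \ref{X2}, each $\Vt_{w'}\cap\kappa^{-1}(\ker\gamma)$ is smooth and irreducible of this dimension. So every irreducible component of $D$ is the closure of one of these sets.

If $w'$ occurs in this way, then \ref{X3} gives $w'\preceq w$ and $\ker\gamma\subseteq\tf^{ww'^{-1}}$. Thus $ww'^{-1}\in\{1,s_\gamma\}$, and $w'=w$ because $s_\gamma w\succ w$. Therefore $D$ is irreducible and generically reduced, hence reduced. By the equality in \ref{X3} for the pair $(w,s_\gamma w)$, it is a closed subscheme of $\Xt_{s_\gamma w}$. So $R_w/(\gamma\circ\kappa)$ is a quotient of $R_{s_\gamma w}$, and we reduce modulo $(s_1,\ldots,s_n)$.
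\end{proof}

\begin{prop}\label{propMult}
Let $f\geq1$, and let $R'$ be the local ring of $(\Xt_{w_0})^f$ at a point of $\Zc^f$, closed or not. Then $R'$ is Cohen-Macaulay, $e(R')\geq\mu_n^f$ and $c(R')\leq f\binom n2$.
\end{prop}

\begin{proof}
By Lemma \ref{lemMonotone}, $e_{w_0}$ is the largest term in \eqref{eqBezout}. So $e_{w_0}\geq\mu_n$, and in particular $\Zc\subseteq\Xt_{w_0}$. The local ring at the generic point of $\Zc^f$ is obtained from a tensor product of $f$ copies of $R_{w_0}$, after extension of the base field. Its multiplicity is thus $e_{w_0}^f$. On a variety the multiplicity does not decrease under specialisation \cite[(40.1)]{nag}, whence the bound on $e(R')$. The bound on $c(R')$ holds because $\Xt_{w_0}$ has codimension $\binom n2$ in the smooth variety $G/B\times\bb$.
\end{proof}

\subsection{Application to the trianguline variety}

All local rings below are excellent $\Q$-algebras. For such rings, having rational singularities is preserved by localisation. It is also insensitive to completion and to the adjunction of power series variables.

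If $A$ has rational singularities and dimension $d\geq1$, then
\begin{equation}\label{eqHW}
	e(A)\leq\binom{c(A)+d}{d}.
\end{equation}
This is a weak form of the bound in \cite{hw}, whose proof we recall. Let $J$ be a minimal reduction of $\m_A$. The Brian\c con-Skoda theorem of Lipman-Teissier \cite[Theorem 2.1]{lt} gives $\m_A^d\subseteq\overline{J^d}\subseteq J$. The ring $A/J$ has length $e(A)$ and its maximal ideal has $c(A)$ generators, so \eqref{eqHW} follows by counting monomials.

\begin{lem}\label{lemNotRational}
Let $n\geq40$ and $f\geq1$. Let $R'$ be a Cohen-Macaulay local ring with $e(R')\geq\mu_n^f$ and $c(R')\leq f\binom n2$. Let $A$ be a quotient of $R'$ by a regular sequence, possibly empty, and assume that $\dim A=fn$. Then $A$ does not have rational singularities.
\end{lem}

\begin{proof}
Put $c=f\binom n2$ and $d=fn$. Divide by the elements of the regular sequence one at a time. If the element is not in the square of the maximal ideal, the embedding codimension is unchanged and the multiplicity does not decrease. Otherwise the embedding codimension increases by one and the multiplicity is at least doubled. So there is $j\geq0$ such that $c(A)\leq c+j$ and $e(A)\geq2^j\mu_n^f$.

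Suppose that $A$ has rational singularities, and write $\mathrm e=\exp(1)$. As $c\geq d$, inequality \eqref{eqHW} gives
\[
	2^j\mu_n^f\leq\binom{c+j+d}{d}\leq2^j\binom{c+d}{d}\leq2^j\left(\frac{\mathrm e(n+1)}2\right)^{fn}.
\]
Using $n!\leq\mathrm e\sqrt n\,(n/\mathrm e)^n$ and $ab\geq(n^2-1)/4$, we obtain
\[
	2^{(n^2-1)/4}\leq\mathrm e\sqrt n\left(\frac{n(n+1)}2\right)^n.
\]
For $n\geq40$ we have $n(n+1)/2\leq\frac{820}{1024}\,2^{n/4}$: this is an equality for $n=40$, and $(n+2)/n<2^{1/4}$. Hence $(1024/820)^n\leq2^{1/4}\mathrm e\sqrt n$, which is false for $n\geq40$.
\end{proof}

We now recall the local model theorem. Let $f=[K:\Q_p]$ and $x=(r,\underline\delta)\in\Xtri(\bar r)$. Assume that $\underline\delta$ is locally algebraic with distinct weights at each embedding of $K$. Assume also that it is \emph{generic}, which means that for $i\neq j$ neither $\delta_i\delta_j^{-1}$ nor $\delta_i\delta_j^{-1}|\cdot|_K$ is algebraic. Let $w\in(\Sc_n)^f$ describe the order of the weights of $\underline\delta$. The point is \emph{strictly dominant} if $w=(w_0,\ldots,w_0)$.

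By \cite[\S3.7]{bhs3}, the module $D_{\mathrm{rig}}(r)[1/t]$ has a unique triangulation of parameter $\underline\delta$. This triangulation, the Hodge filtration and Fontaine's nilpotent operator define a point $x_{\mathrm{pdR}}$ of $X_w=\prod_\tau X_{w_\tau}$. Up to formally smooth morphisms, the completions of $\Xtri(\bar r)$ at $x$ and of $X_w$ at $x_{\mathrm{pdR}}$ are isomorphic. The relative position of the two flags is denoted by $w_x$. The nilpotent operator is zero when $r$ is de Rham.

We note two consequences of the definitions. First, $x_{\mathrm{pdR}}$ does not change when $\underline\delta$ is multiplied by an algebraic character. Second, $w_x=w$ when $x$ lies in the smooth Zariski-open subset $\Utri(\bar r)$, where $\underline\delta$ is the parameter of a triangulation of $D_{\mathrm{rig}}(r)$ itself.

\begin{thm}\label{thmTri}
Let $x$ be as above and strictly dominant. Assume that $w_x=(v,\ldots,v)$, or that $r$ is de Rham and $w_x\preceq(v,\ldots,v)$. Then $\widehat\Oc_{\Xtri(\bar r),x}$ has multiplicity at least $\mu_n^f$ and embedding codimension at most $f\binom n2$. If $n\geq40$, it does not have rational singularities.
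\end{thm}

\begin{proof}
In both cases $x_{\mathrm{pdR}}$ corresponds to a point of $\Zc^f\subseteq(\Xt_{w_0})^f$. Multiplicity and embedding codimension are invariant under formally smooth morphisms, so the bounds follow from Proposition \ref{propMult}. If the singularity at $x$ were rational, then the local ring of $(\Xt_{w_0})^f$ at the generic point of $\Zc^f$ would have rational singularities. That ring has dimension $fn$, so this contradicts Lemma \ref{lemNotRational} when $n\geq40$.
\end{proof}

\subsection{Application to unitary eigenvarieties}\label{ssecGlobal}

We place ourselves in the unitary setting, and put $Y=Y(U^p,\bar\rho)$ and $f=[F^+:\Q]$, so that $\dim Y=fn$. The \emph{Taylor-Wiles hypotheses} are those of \cite[\S5.1]{bhs3}: $p>2$, $\zeta_p\notin F$, the restriction of $\bar\rho$ to $\mathrm{Gal}(\overline F/F(\zeta_p))$ has adequate image, and $U^p$ is small enough. Under these hypotheses there is a patched eigenvariety $X_p(\bar\rho)$ with the following properties, see \cite[\S3, \S4]{bhs1}, \cite[\S3]{bhs2} and \cite[\S5.1, \S5.4]{bhs3}.
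\begin{enumerate}[label=(P\arabic*)]
\item\label{P1}
After a fixed twist of the characters, $X_p(\bar\rho)$ is a union of irreducible components of $\mathfrak X_{\bar\rho^p}\times\prod_{u\mid p}\Xtri(\bar\rho_u)\times\mathbb U^g$. Here $\mathfrak X_{\bar\rho^p}$ is the product of the framed deformation spaces at the bad places away from $p$, and $\mathbb U^g$ is an open polydisc. Points of dominant algebraic weight become strictly dominant.
\item\label{P2}
There are functions $\xi_1,\ldots,\xi_q$ on $X_p(\bar\rho)$, where $q=\dim X_p(\bar\rho)-\dim Y$, and a Cohen-Macaulay sheaf $\M_\infty$ with full support, such that $Y$ is the schematic support of $\M_\infty/(\xi_1,\ldots,\xi_q)\M_\infty$.
\item\label{P3}
The points of $Y$ which map to the smooth locus of $\mathfrak X_{\bar\rho^p}$ and to $\prod_{u\mid p}\Utri(\bar\rho_u)$ form a dense Zariski-open subset $Y^\circ$. (It contains the crystalline classical points of small slope and very regular weight.)
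\end{enumerate}

\begin{thm}\label{thmGlobal}
Under the Taylor-Wiles hypotheses, there are infinitely many $y\in Y$ such that $e(\Oc_{Y,y})\geq\mu_n^f$ and such that, if $n\geq40$, the singularity of $Y$ at $y$ is not rational.
\end{thm}

\begin{proof}
Apply Lemma \ref{lemWeights} to the intersection of $Y^\circ$ with an irreducible component. We get an affinoid $Z\subseteq Y^\circ$, and points $y'\in Z$ of algebraic weight whose permutation is $v$ at each of the $f$ embeddings and whose weight gaps are as large as we wish.

These points are generic when the gaps are large. Indeed, at a place $u\mid p$, the valuation of $(\delta_i\delta_j^{-1})(p)$ is bounded on $Z$. If $\delta_i\delta_j^{-1}$ or $\delta_i\delta_j^{-1}|\cdot|_u$ were algebraic, this valuation would differ by a bounded amount from the sum of the weights of $\delta_i\delta_j^{-1}$. That is impossible, as these weights are large and all have the same sign. Since $y'\in Y^\circ$, its two flags are in relative position $v$ at every embedding.

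Write the weight of $y'$ as $w\cdot\lambda$ with $\lambda$ dominant, and define $y$ by $y'=w\cdot y$. As $M(w\cdot\lambda)\subseteq M(\lambda)$, Proposition \ref{propFunctor} shows that $y\in Y$. We obtain infinitely many points $y$ in this way. Each of them has the same Galois representation as $y'$, and their characters differ by an algebraic character. So $y$ maps to a smooth point of $\mathfrak X_{\bar\rho^p}$, and its image in each $\Xtri(\bar\rho_u)$ satisfies the hypotheses of Theorem \ref{thmTri}.

By \ref{X1}, the product in \ref{P1} is normal and Cohen-Macaulay at $y$. In particular it is locally irreducible, so it coincides with $X_p(\bar\rho)$ near $y$. By Theorem \ref{thmTri}, the Cohen-Macaulay ring $R'=\Oc_{X_p(\bar\rho),y}$ satisfies $e(R')\geq\mu_n^f$ and $c(R')\leq f\binom n2$.

We finish as in \cite[\S5.4]{bhs3}. Let $Y_1\subseteq X_p(\bar\rho)$ be the subspace defined by $\xi_1,\ldots,\xi_q$. By \ref{P2} it contains $Y$ and has the same points. So the $\xi_i$ form a regular sequence in $R'$, and $Y_1$ is Cohen-Macaulay near $y$. At the points of $Y^\circ$, the space $X_p(\bar\rho)$ is smooth and $\M_\infty$ is locally free, so $Y_1=Y$ there. The ideal of $Y$ in $Y_1$ thus has nowhere dense support, and it vanishes near $y$. Hence $\Oc_{Y,y}=R'/(\xi_1,\ldots,\xi_q)$. It follows that $e(\Oc_{Y,y})\geq e(R')\geq\mu_n^f$, and Lemma \ref{lemNotRational} gives the last assertion.
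\end{proof}

\end{document}
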